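\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\cube}{\{\pm1\}^N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{The Limits of Convex List Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Random binary codes of rate $\Omega(\eps^2)$ are list decodable from a
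$(1-\eps)/2$ fraction of errors, but polynomial-time decoding has remained at
rate about $\eps^3$ since [Guruswami and Rudra, STOC 2006]. A line of work
starting with [Alev et al., SODA 2020] decodes binary codes by semidefinite
programming. It has reached the Johnson radius for Ta-Shma's direct sum codes,
and no more.

We determine how far this method can go. Take \emph{any} binary code that is list
decodable to radius $(1-\eps)/2$ and has rate $\gg\eps^3\log^2(1/\eps)$. We show
that \emph{every} semidefinite relaxation of it of size at most $2^{\eps^3N}$,
where $N$ is the block length, has a feasible point within that radius of almost
every received word. Linear programs of linear size avoid this failure at rate
$\Omega(\eps^3)$, so the exponent $3$ is exact. For balanced codes near the
Gilbert--Varshamov bound, including Ta-Shma's, the failure begins essentially at
the Johnson radius. Both results hold for constant $\eps$, for nonlinear codes, and
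for Sum-of-Squares programs that take proximity to the received word as an axiom.

The main tool is a hypercontractive inequality for matrix square roots. After
noise is applied, a positive semidefinite matrix-valued function on the cube has a
square root whose Fourier weight decays exponentially with the level.

\tableofcontents

\section{Introduction}\label{sec:intro}

We study list decoding of binary codes at noise rates close to $1/2$. A code
$\Cc\subseteq\cube$ is \emph{$(\eps,L)$-list decodable} if for every
$y\in\cube$ at most $L$ codewords satisfy $\ip yc\ge\eps N$, that is, lie
within relative distance $(1-\eps)/2$ of $y$. The best possible rate is
$\Theta(\eps^2)$. Guruswami and Rudra~\cite{GR08} obtained polynomial-time
decoding at rate $\Omega(\eps^3)$ by concatenation, and improving this exponent is
a central open problem on binary codes (see the survey~\cite{Dor24}).

For minimum distance, the analogous cubic barrier was broken by the direct sum
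codes of Ta-Shma~\cite{TS17}. They are \emph{$\beta$-balanced}, meaning that
$|\ip c{c'}|\le\beta N$ for distinct codewords, and they have rate $\beta^{2+o(1)}$.
Alev, Jeronimo, Quintana, Srivastava and Tulsiani~\cite{AJQST20} showed how to
list decode direct sum codes with the Sum-of-Squares (SOS) hierarchy. Their method
led to unique decoding of Ta-Shma's codes~\cite{JQST20}, and then to list decoding
up to the Johnson radius $\eps\approx\sqrt\beta$~\cite{RR23}. Reaching
$\eps=\beta^{1-o(1)}$ would give the optimal exponent. Over large alphabets, SOS
does pass the Johnson radius and reaches capacity~\cite{JMST25}. It is therefore
natural to ask whether a stronger relaxation, or a better code, can do the same
over the binary alphabet. We show that neither can.

\medskip\noindent\textbf{Refutations.}\enspace
The simplest input to a list decoder is a uniformly random word $y$. If the rate
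is at most $\eps^2/2$, a union bound shows that its list is empty with high
probability. We ask only that the relaxation notice this. A convex set
$\mathcal K\supseteq\Cc$ \emph{refutes $y$ at level $\eps$} if $\ip yu\le\eps N$
for all $u\in\mathcal K$. The relaxation of~\cite{AJQST20} for expander walks
refutes random words, because its feasible points can be rounded to direct sums
with nearly the same agreement. So does the linear program describing the inner
codes of a concatenated code. In neither example does the relaxation have to
describe the base or outer code, which is decoded separately.

Our bounds hold in a more general model (Definition~\ref{def:ref}). A \emph{proof
space} is any linear space $U$ of real functions on $\Cc$, and a refutation writes
$\eps N-\ip yc$ as a \emph{quotient} of two sums of squares from $U$. A
semidefinite relaxation of size $S$ gives a proof space of dimension at most
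$S^2+1$. The denominator accounts for SOS programs in which $\ip yc\ge\eps N$ is
an axiom, so that the constraints themselves depend on $y$.

\medskip\noindent\textbf{Our Results.}\enspace
The first theorem locates the highest rate at which a list decodable code can have
a useful relaxation.

\begin{theorem}[Cubic Threshold]\label{thm:cubic}
There are absolute constants $C,\eps_0>0$ such that the following hold for
$0<\eps\le\eps_0$.
\begin{itemize}
\item{[Lower Bound]} Suppose $N\ge2$ and $\eps^3N\ge\log N$. Let
$\Cc\subseteq\cube$ be $(\eps,\sqrt{|\Cc|})$-list decodable with rate at least
$C\eps^3\log^2(1/\eps)$. Every semidefinite relaxation of size at most
$2^{\eps^3N}$, and every proof space of at most that dimension, refutes at most a
$2^{-\eps^3N}$ fraction of all words at level $\eps$.
\item{[Upper Bound]} For infinitely many $N$ there is an $(\eps,C/\eps^3)$-list
decodable code of rate at least $\eps^3/C$ with a linear programming relaxation of
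size $O_\eps(N)$ that refutes a $1-o(1)$ fraction of all words at level $\eps$.
\end{itemize}
\end{theorem}

The upper bound is ordinary concatenation. The lower bound assumes nothing about
how the code is built, and it allows exponentially large lists. The second theorem
concerns the codes that motivated~\cite{AJQST20}.

\begin{theorem}[Johnson Barrier]\label{thm:johnson}
There are absolute constants $c_0,\beta_0>0$ such that the following holds for
$0<\beta\le\beta_0$ and $0\le\gamma\le2$. Let $\Cc\subseteq\cube$ be
$\beta$-balanced with rate at least $\beta^{2+\gamma}$, and suppose
$m=\lfloor\beta^{2+\gamma}N/\log(1/\beta)\rfloor\ge\max\{2,\log N\}$. Every proof
space of dimension at most $2^m$ refutes at most a $2^{-m}$ fraction of all words
at level
\[
\eps=c_0\,\beta^{(1+\gamma)/2}/\log(1/\beta).
\]
\end{theorem}

Ta-Shma's codes have $\gamma=o(1)$. A random word has correlation at most
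$\beta^{1-o(1)}$ with every codeword, but no relaxation of subexponential size
certifies a bound below $\beta^{1/2+o(1)}$. Up to the $o(1)$, this is the radius
reached in~\cite{RR23}.

\begin{remark}
These are unconditional lower bounds for convex certificates, not for all
algorithms. They do not exclude a decoder that rejects random words by algebraic
means. Whether polynomial-time list decoding is possible at rate
$\eps^{3-\Omega(1)}$ remains open, as does the power of $\log(1/\eps)$ in
Theorem~\ref{thm:cubic}.
\end{remark}

\noindent\textbf{Our techniques.}\enspace
We use only one property of the code: two random codewords are exponentially
unlikely to be correlated. We evaluate a supposed refutation on a noisy codeword,
keeping only the Fourier levels below some $m$ in the received word. The difficulty
is to show that this truncation nearly preserves positivity for an arbitrary proof
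space. We do so by constructing matrix square roots one coordinate at a time, while
controlling a Schatten norm with exponent just above $1$. The refutation then
becomes a differential inequality in the noise parameter, which a polynomial of
degree less than $m$ can satisfy only if it is exponentially small.

\medskip\noindent\textbf{Related work.}\enspace
Ghazi and Lee~\cite{GL15} proved hierarchy lower bounds for decoding random LDPC
codes. Lee, Raghavendra and Steurer~\cite{LRS15} proved the first superpolynomial
size bounds for general semidefinite relaxations of explicit problems, using the
factorization theorem of~\cite{FMPTW15,GPT13}. Our proof spaces are their subspace
certificates with a denominator added. Exponential bounds were recently obtained
for CSPs by Kothari and Lin~\cite{KL26}, and for the matching polytope
in~\cite{OAI26}. We claim no priority for exponential semidefinite lower bounds as
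such. Our contribution is a threshold that is valid for all codes.

Truncating a planted distribution is the pseudo-calibration method of Barak et
al.~\cite{BHKKMP16}. Reading hardness from the overlap of two independent signals
is the Franz--Parisi criterion of Bandeira et al.~\cite{BEHSWZ22}. Our setting
differs from the usual one, since the planted and random distributions may be
\emph{easy} to tell apart in low degree. For example, a direct sum code on walks has
$\Omega(N)$ disjoint parity checks of weight four, and these detect a noisy codeword
for any constant $\eps$.

The square root theorem is modeled on the matrix hypercontractivity of Ben-Aroya,
Regev and de Wolf~\cite{BRW08}, which tensorizes an inequality of Ball, Carlen and
Lieb~\cite{BCL94}. We handle second derivatives in the manner of Ricard and
Xu~\cite{RX16}. Lemma~\ref{lem:normal} is a weak form of Forster's
transform~\cite{For02} and its extension to degenerate point sets~\cite{HKLM20}.

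\section{Preliminaries}\label{sec:prelim}

\subsection{Relaxations and Refutations}

The rate of $\Cc\subseteq\cube$ is $(\log|\Cc|)/N$. A \emph{semidefinite
relaxation of size $S$} is a set
$\mathcal K=\{\pi(B):B\in\mathcal L,\ B\succeq0\}$ that contains $\Cc$, where
$\mathcal L$ is an affine space of symmetric $S\times S$ matrices and $\pi$ is an
affine map. Linear programs are the diagonal case.

\begin{definition}[Refutation]\label{def:ref}
A \emph{proof space} is a linear space $U$ of functions $\Cc\to\R$. Let
$\Sigma(U)$ be the set of finite sums of squares of elements of $U$. We say that
$U$ \emph{refutes $y$ at level $\eps$} if there are $\sigma,\sigma^*\in\Sigma(U)$
with
\[
\sigma(c)>0\quad\text{and}\quad
\sigma(c)\,\bigl(\eps N-\ip yc\bigr)=\sigma^*(c)\qquad\text{for all }c\in\Cc .
\]
\end{definition}

The space $U$ is fixed, while $\sigma$ and $\sigma^*$ may depend arbitrarily on
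$y$. A refutation at level $\eps$ gives one at each level $\eps'\ge\eps$, by adding
$(\eps'-\eps)N\sigma$ to $\sigma^*$. The next claim is standard.

\begin{claim}[Relaxations give proof spaces]\label{claim:sdp}
For each semidefinite relaxation $\mathcal K$ of size $S$ there is a proof space of
dimension at most $S^2+1$ that refutes, at the same level, every word refuted by
$\mathcal K$.
\end{claim}

\begin{proof}
Choose a feasible $B(c)$ with $\pi(B(c))=c$ for each $c\in\Cc$. Restrict the
program to matrices supported on the range of $\sum_cB(c)$. Every $B(c)$ remains
feasible, and their average is strictly feasible. If $\mathcal K$ refutes $y$,
strong duality gives $a\ge0$ and $A\succeq0$ with
\[
\eps N-\ip yc=a+\Tr(AB(c))=a+\|A^{1/2}B(c)^{1/2}\|_F^2 .
\]
Let $U$ be spanned by $1$ and the entries of $B(c)^{1/2}$, and take $\sigma=1$.
\end{proof}

\begin{remark}[SOS with a proximity axiom]\label{rem:sos}
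Describe the code with any $n$ variables, any equations, and inequalities
$h_1,\dots,h_J\ge0$, all independent of $y$. Fix one satisfying assignment for each
codeword, and put $h_0=1$. On these assignments, a degree-$t$ SOS refutation of the
axiom $\ip yc\ge\eps N$ reads
$-1=\sum_ih_i\sigma_i+(\ip yc-\eps N)\sum_ih_i\sigma_i'$. This is a refutation in
our sense, with $\sigma=\sum_ih_i\sigma_i'$. The space $U$ is spanned by the
products of the $\sqrt{h_i}$ with monomials of degree at most $t$, so it has
dimension at most $(J+1)\binom{n+t}{t}$.
\end{remark}

\subsection{Matrix-Valued Functions on the Cube}

A matrix-valued function on $\cube$ has an expansion
$F(y)=\sum_{I\subseteq[N]}\widehat F(I)\,y_I$, where $y_I=\prod_{i\in I}y_i$. Its
level-$n$ part is denoted by $F_n$, and $\|F\|_p=(\E_y\|F(y)\|_F^p)^{1/p}$. For
$r\in[0,1]$, the noise operator $\T_rF=\sum_nr^nF_n$ is an averaging operator, so
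it preserves positive semidefiniteness.

\subsection*{Notation}
\begin{itemize}\setlength\itemsep{0pt}
\item $\log$ is to base $2$, and PSD means positive semidefinite.
\item In expectations, $y$ is a uniform word and $c,c'$ are independent uniform
codewords.
\item $\eps$ is the level of a refutation, and $\beta$ bounds the correlation of
codewords.
\item $S$ is a size or a dimension, and $m$ is the level at which we truncate.
\end{itemize}

\section{Proof Strategy and Organization}\label{sec:strategy}

\paragraph{Where the exponent comes from.}
Suppose a code of rate $R$ is decoded through disjoint local views. To reject
random noise, each view must have rate $O(\eps^2)$. Fixing the views on an
$\Omega(R/\eps^2)$ fraction of the coordinates then uses only a small part of the
message. So exponentially many codewords agree on those coordinates, and list
decodability forces $R/\eps^2=O(\eps)$. We reach nearly the same conclusion without
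assuming any local views.

\paragraph{A truncated planted functional.}
Refutations give PSD matrices $A(y),A^*(y)$ and vectors $v(c)$ with
$v^\top Av\cdot(\eps N-\ip yc)=v^\top A^*v$. Draw $y$ as a noisy copy of $c$ with
correlation $r>\eps$. The middle factor is then typically negative, so the
expectation of $v^\top Av$ must fall steeply as $r$ grows. This alone is no
contradiction, because $A(y)$ may vanish on noisy codewords. We therefore keep only
the terms of degree less than $m$ in $r$. If positivity survives, the truncated
expectation also falls steeply. Being a polynomial of low degree, it must then be
tiny at $r=0$, where it equals the fraction of refuted words.

\paragraph{Positivity.}
Truncation does not change $HH^\top$ when $H$ has degree less than $m/2$. We show
that $\T_\eta A=HH^\top$, where the part of $H$ from level $m/2$ on is
exponentially small in $m$, with a base of our choice. This requires only
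$\eta\approx1/\sqrt{\ln(eN/m)}$. The assumption on the code ensures that truncation
amplifies the error by at most $5^m$, up to a factor $4S$.

\subsection*{Organization of Results}
Section~\ref{sec:root} proves the square root theorem. Section~\ref{sec:framework}
derives an abstract lower bound in terms of one moment of $\ip c{c'}$.
Sections~\ref{sec:inst1} and~\ref{sec:inst2} apply it to list decodable codes and
to balanced codes, and give the matching upper bounds. Standard facts are collected
in Appendix~\ref{app}.

\section{Square Roots of Noisy PSD Functions}\label{sec:root}

\begin{theorem}[Square Root Theorem]\label{thm:root}
Let $q,\theta\in(0,1]$ and $0<\eta\le\theta\sqrt q/9$. Let $A$ map $\cube$ to
$s\times s$ PSD matrices of trace at most $1$. There is a function $H$, whose
values are matrices with $s$ rows, such that $\T_\eta A=HH^\top$ and
\[
\|H_n\|_2^2\le\theta^{2n}\left(s\binom Nn\right)^{q}\qquad\text{for }0\le n\le N.
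\]
\end{theorem}

Fix such $q,\theta,\eta$ for this section, and put $p=1+q$.

\subsection{One Coordinate}

\begin{lemma}[Two-point inequality]\label{lem:two}
Let $P,D$ be symmetric with $P\pm D\succeq0$. Define
\[
G_0=\frac{\sqrt{P+\eta D}+\sqrt{P-\eta D}}2,\qquad
G_1=\frac{\sqrt{P+\eta D}-\sqrt{P-\eta D}}2,
\]
and let
$X=\begin{pmatrix}G_0\\G_1/\theta\end{pmatrix}
\begin{pmatrix}G_0\\G_1/\theta\end{pmatrix}^{\!\top}$. Then
\[
\Tr X^p\le\tfrac12\bigl(\Tr(P+D)^p+\Tr(P-D)^p\bigr).
\]
\end{lemma}

\begin{proof}
By continuity we may assume $P\pm D\succ0$. We use the Hessian
$\Q_M(E)=\frac{d^2}{dt^2}\Tr(M+tE)^p\big|_{t=0}$, whose properties are listed in
Fact~\ref{fact:hess}. Put $J=\Q_P(D)$ and $M_t=P+tD$. For $|t|\le1$ we have
$(1-|t|)P\preceq M_t\preceq(1+|t|)P$. We compare both sides of the inequality with
$\Tr P^p$.

\emph{The right side.} We have $\Q_{M_t}(D)\ge\Q_{2P}(D)\ge J/2$. By Taylor's
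formula,
\begin{equation}\label{eq:gain}
\tfrac12\bigl(\Tr M_1^p+\Tr M_{-1}^p\bigr)-\Tr P^p
=\frac12\int_{-1}^1(1-|t|)\,\Q_{M_t}(D)\,dt\ \ge\ \frac J4 .
\end{equation}

\emph{The left side.} Let $Z=G_1^2/\theta^2$. The nonzero eigenvalues of $X$ are
those of $G_0^2+Z$. Since $G_0^2+G_1^2=P$, we get $\Tr X^p\le\Tr(P+Z)^p$. If $a>0$
is the least eigenvalue of $P$, then for $t\in(0,1]$,
\[
\Q_{P+tZ}(Z)\le\Q_{t(Z+a\,\mathrm{Id})}(Z)\le pq\,t^{q-1}\Tr Z^p .
\]
As $\int_0^1(1-t)t^{q-1}dt=1/(pq)$, Taylor's formula gives
\begin{equation}\label{eq:cost}
\Tr X^p-\Tr P^p\le p\Tr(P^qZ)+\Tr Z^p .
\end{equation}
We bound both terms using $W=\Tr(P^qG_1^2)=\|P^{q/2}G_1\|_F^2$.

Write $G_1=\frac12\int_{-\eta}^{\eta}Y_t\,dt$, where $Y_t=\frac d{dt}\sqrt{M_t}$.
In an eigenbasis of $M_t$ with eigenvalues $\lambda_i$, the entries of $Y_t$ are
$D_{ij}/(\sqrt{\lambda_i}+\sqrt{\lambda_j})$. For $|t|\le\eta$ we have
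$P\preceq2M_t$. Since $x\mapsto x^q$ is operator monotone,
\[
\Tr(P^qY_t^2)\le2^q\Tr(M_t^qY_t^2)
\le2^q\sum_{i,j}D_{ij}^2\max(\lambda_i,\lambda_j)^{q-1}
\le\frac{2^q}q\Q_{M_t}(D)\le\frac{2J}q .
\]
The last step uses $\Q_{M_t}(D)\le\Q_{P/2}(D)=2^{1-q}J$. The triangle inequality
for the Frobenius norm now gives
\begin{equation}\label{eq:W}
W\le2\eta^2J/q .
\end{equation}

It remains to bound $\Tr Z^p$. Operator monotonicity of the square root gives
\[
\pm G_1\preceq\tfrac12\bigl(\sqrt{1+\eta}-\sqrt{1-\eta}\bigr)P^{1/2}
\preceq\eta P^{1/2}.
\]
For $z>0$, let $\Pi_z$ project onto the eigenvectors of $2\eta P^{1/2}$ with
eigenvalue at most $z$. Then $\Pi_zG_1\Pi_z$ has operator norm at most $z/2$. Let
$\mu_i$ be the eigenvalues of $G_1$. In an eigenbasis of $G_1$, the $i$th diagonal
entry of $G_1-\Pi_zG_1\Pi_z$ has absolute value at least $|\mu_i|-z/2$. Therefore
\[
\sum_{|\mu_i|>z}\mu_i^2\le4\|G_1-\Pi_zG_1\Pi_z\|_F^2
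\le8\Tr\bigl((\mathrm{Id}-\Pi_z)G_1^2\bigr).
\]
Integrating against $2qz^{2q-1}dz$ gives $\sum_i|\mu_i|^{2p}\le8(2\eta)^{2q}W$.
Since $2\eta\le\theta$, this implies $\Tr Z^p\le8W/\theta^2$. By~\eqref{eq:W}, the
right side of~\eqref{eq:cost} is at most
\[
\frac{10W}{\theta^2}\le\frac{20\eta^2J}{q\theta^2}\le\frac{20}{81}J\le\frac J4 .
\]
Together with~\eqref{eq:gain}, this proves the lemma.
\end{proof}

\subsection{Tensorization}

\begin{proof}[Proof of Theorem~\ref{thm:root}]
We define PSD matrices $X^{(i)}(y_{i+1},\dots,y_N)$ of order $2^is$, starting from
$X^{(0)}=A$. For each fixed $y_{i+1},\dots,y_N$, write $X^{(i-1)}=P+y_iD$, and let
$X^{(i)}$ be the matrix $X$ of Lemma~\ref{lem:two}. By that lemma,
$\E\Tr(X^{(i)})^p$ does not increase with $i$. Moreover,
\[
\begin{pmatrix}\mathrm{Id}&\theta y_i\mathrm{Id}\end{pmatrix}X^{(i)}
\begin{pmatrix}\mathrm{Id}&\theta y_i\mathrm{Id}\end{pmatrix}^{\!\top}
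=(G_0+y_iG_1)^2=P+\eta y_iD,
\]
which is $X^{(i-1)}$ with noise applied to coordinate $i$. Index the $s\times s$
blocks of the constant matrix $X=X^{(N)}$ by pairs of subsets of $[N]$. By
induction,
\[
\T_\eta A(y)=\sum_{I,I'}\theta^{|I|+|I'|}y_Iy_{I'}X_{I,I'}
\qquad\text{and}\qquad\Tr X^p\le\E\Tr A^p\le1 .
\]
Let $L_I$ be block row $I$ of $X^{1/2}$, and set $H(y)=\sum_I\theta^{|I|}y_IL_I$.
Then $HH^\top=\T_\eta A$ and $\|H_n\|_2^2=\theta^{2n}\sum_{|I|=n}\Tr X_{I,I}$. The
last sum is $\Tr(\Pi X)$ for a projection $\Pi$ of rank $s\binom Nn$. By H\"older's
inequality it is at most $(s\binom Nn)^{q/p}\le(s\binom Nn)^q$.
\end{proof}

\section{Abstract Lower Bound Framework}\label{sec:framework}

This section proves the following theorem, in which the code enters through a
single moment.

\begin{theorem}[Refutation Lower Bound]\label{thm:main}
There is an absolute constant $K$ such that the following holds. Let
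$\Cc\subseteq\cube$, let $2\le m\le N$ be an integer, and let
$\beta\ge\sqrt{m/N}$ satisfy $\E_{c,c'}|\ip c{c'}|^m\le(\beta N)^m$. Suppose
$\eps>0$ and
\begin{equation}\label{eq:range}
\frac{Km}N\ \le\ \eps^2\ \le\ \frac{m}{K\beta N\ln(eN/m)} .
\end{equation}
Then a proof space of dimension $S$ refutes at most an $NS^22^{-6m}$ fraction of
all words at level $\eps$.
\end{theorem}

We assume these hypotheses throughout the section, and set
\begin{gather*}
\theta=10^{-12},\qquad K=(36/\theta)^2,\qquad q=1/\ln(eN/m),\\
\eta=\theta\sqrt q/9,\qquad\rho=\sqrt{m/(\beta N)},\qquad\tau=S^2\,10^{-3m}.
\end{gather*}
Then $q\le1$ and $\rho\le1$. Also,~\eqref{eq:range} gives $\beta\le1$ and
$4\eps\le\eta\rho$.

\subsection{Normalizing the Refutations}

\begin{lemma}[Normal form]\label{lem:normal}
Suppose a proof space of dimension $S$ refutes some word at level $\eps\le1$. There
are $1\le s\le S$, vectors $v(c)\in\R^s$, and PSD matrices $A(y),A^*(y)$ such that:
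\begin{enumerate}
\item $\E_cv(c)v(c)^\top=\mathrm{Id}$, and $|v(c)|^2\le4S$ for all $c$;
\item $\Tr A(y)=1$ if $y$ is refuted and $A(y)=0$ otherwise, and $\Tr A^*(y)\le2N$;
\item $v(c)^\top A(y)v(c)\cdot(\eps N-\ip yc)=v(c)^\top A^*(y)v(c)$ for all $y$ and
$c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u(c)\in\R^S$ list the values at $c$ of a basis of $U$. Since some
$\sigma\in\Sigma(U)$ is positive on $\Cc$, no $u(c)$ is zero. For a subspace $V$
let $\nu(V)=\Pr_c[u(c)\in V]$. Choose $V$ to maximize $\nu(V)-\dim V/(2S)$.
Comparison with $\R^S$ gives $\nu(V)\ge1/2$, so $s=\dim V\ge1$. By maximality,
\begin{equation}\label{eq:V}
\dim V-\dim V'\le2S\bigl(\nu(V)-\nu(V')\bigr)\qquad\text{for all subspaces }
V'\subseteq V .
\end{equation}
In particular, $V$ is spanned by the $u(c)$ with $c$ in
$\Cc_V=\{c:u(c)\in V\}$. For weights $w\colon\Cc_V\to(0,1]$, define an operator on
$V$ and a potential by
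\[
M_w=\frac1{|\Cc|}\sum_{c\in\Cc_V}w(c)u(c)u(c)^\top,\qquad
g(w)=\frac1{|\Cc|}\sum_{c\in\Cc_V}\ln w(c)-\frac{\ln\det M_w}{2S}.
\]

We claim that $g$ is bounded above. Choose $\mathcal B\subseteq\Cc_V$ greedily, in
order of decreasing weight, so that its vectors form a basis of $V$. For $t\ge0$,
apply~\eqref{eq:V} to the span of the vectors of weight at least $e^{-t}$. It shows
that
\[
\bigl|\{c\in\mathcal B:w(c)<e^{-t}\}\bigr|
\le\frac{2S}{|\Cc|}\,\bigl|\{c\in\Cc_V:w(c)<e^{-t}\}\bigr| .
\]
Integrating over $t$ gives
$\sum_{\mathcal B}\ln(1/w)\le\frac{2S}{|\Cc|}\sum_{\Cc_V}\ln(1/w)$. There are
finitely many possible bases, so $\det M_w\ge\kappa\prod_{\mathcal B}w$ for some
$\kappa>0$ independent of $w$. Hence $g(w)\le\ln(1/\kappa)/(2S)$.

Start with $w\equiv1$. While some $c$ has $\ell=w(c)\,u(c)^\top M_w^{-1}u(c)>4S$,
halve $w(c)$. This multiplies $\det M_w$ by $1-\ell/(2|\Cc|)$, so it increases $g$
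by at least $(1-\ln2)/|\Cc|$. The process therefore stops. Put
$v(c)=\sqrt{w(c)}\,M_w^{-1/2}u(c)$ on $\Cc_V$, and set $v=0$ and $w=0$ elsewhere.
Identifying $V$ with $\R^s$ gives item~1.

For a refuted word, $w\sigma$ and $w\sigma^*$ are PSD quadratic forms in $v$. Call
their matrices $A(y)$ and $A^*(y)$. Since $\Tr A(y)=\E_c[w\sigma]>0$, we can scale
both so that this trace is $1$. Item~3 holds, and averaging it over $c$ gives
$\Tr A^*(y)\le2N$. For all other words, set both matrices to zero.
\end{proof}

\subsection{The Truncated Planted Functional}

Fix $v$ as in Lemma~\ref{lem:normal}. For an $s\times s$ matrix-valued function
$F$, define
\[
a_j(F)=\E_c\bigl[v(c)^\top F_j(c)\,v(c)\bigr]\qquad\text{and}\qquad
\Phi_F(r)=\sum_{j<m}a_j(F)\,r^j .
\]
Without the restriction $j<m$, the sum would be the expectation of
$v(c)^\top F(y)v(c)$ for an $r$-correlated copy $y$ of a random codeword $c$.

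\begin{lemma}[Bounded amplification]\label{lem:bounded}
We have $\sum_{j\le m}\rho^j|a_j(F)|\le4S\cdot5^m\|F\|_2$.
\end{lemma}

\begin{proof}
Let $B_I=\E_c[c_I\,v(c)v(c)^\top]$, so that
$a_j(F)=\sum_{|I|=j}\ip{\widehat F(I)}{B_I}$. By Cauchy--Schwarz and Parseval, it
suffices to prove that $\sum_{|I|\le m}\rho^{2|I|}\|B_I\|_F^2\le(4S)^2\,25^m$.
Writing $k_j(c,c')=\sum_{|I|=j}c_Ic'_I$, we have
\[
\sum_{|I|=j}\|B_I\|_F^2=\E_{c,c'}\bigl[\ip{v(c)}{v(c')}^2k_j(c,c')\bigr]
\le(4S)^2\E_{c,c'}|k_j(c,c')| .
\]
Now $k_j$ is the coefficient of $z^j$ in $\prod_i(1+zc_ic_i')$. For complex $z$,
this product has modulus at most $\exp(|z|\,|\ip c{c'}|+|z|^2N/2)$. Let
$t=\max\{|\ip c{c'}|,\beta N\}$, and apply Cauchy's estimate on the circle
$|z|=m/t$. Since $\beta^2N\ge m$, we get $|k_j|\le e^{3m/2}(t/m)^j$. For $j\le m$
it follows that
\[
\rho^{2j}\E|k_j|\le e^{3m/2}\,\E\Bigl(\frac t{\beta N}\Bigr)^{m}\le2e^{3m/2}.
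\]
Finally, $2(m+1)e^{3m/2}\le25^m$.
\end{proof}

\begin{lemma}[Positivity lemma]\label{lem:positive}
If every $A(y)$ is PSD with trace at most $1$, then $\Phi_A(r)\ge-\tau$ for all
$r\in[0,\eta\rho]$.
\end{lemma}

\begin{proof}
Write $\T_\eta A=HH^\top$ as in Theorem~\ref{thm:root}. Split $H=H'+H''$, where
$H'$ consists of the levels below $m/2$. For $n\ge m/2$ we have
$\binom Nn^q\le(2eN/m)^{qn}\le(2e)^n$. By Fact~\ref{fact:hyper},
$\|H_n\|_4\le\sqrt S\,(5\theta)^n$ for these $n$. Summing over them gives
$\|H''\|_4\le2\sqrt S\,(5\theta)^{m/2}$. Let
\[
E=HH^\top-H'H'^\top=HH''^\top+H''H^\top-H''H''^\top .
\]
Since $\|H(y)\|_F^2=\Tr\T_\eta A(y)\le1$ for every $y$,
\[
\|E\|_2\le2\|H''\|_4+\|H''\|_4^2\le8S(5\theta)^{m/2}.
\]
Put $r'=r/\eta\le\rho$. Then
$\Phi_A(r)=\Phi_{\T_\eta A}(r')=\Phi_{H'H'^\top}(r')+\Phi_E(r')$. The function
$H'H'^\top$ has degree less than $m$, so
\[
\Phi_{H'H'^\top}(r')=\E_c\bigl[v(c)^\top\,\T_{r'}(H'H'^\top)(c)\,v(c)\bigr]\ge0 .
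\]
By Lemma~\ref{lem:bounded}, $|\Phi_E(r')|\le32S^2\,5^m(5\theta)^{m/2}\le\tau$.
\end{proof}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that some word is refuted. Take $v,A,A^*$ from
Lemma~\ref{lem:normal}, and abbreviate $a_j=a_j(A)$ and $\Phi=\Phi_A$. The fraction
of refuted words is $\E_y\Tr A(y)=\Phi(0)$.

For fixed $c$, the product $\ip yc\,y_I$ consists of $|I|$ monomials of degree
$|I|-1$ and $N-|I|$ monomials of degree $|I|+1$. Each takes the value $c_I$ at
$y=c$. Item~3 of Lemma~\ref{lem:normal} therefore gives, with $a_{-1}=0$,
\[
a_j(A^*)=\eps Na_j-(j+1)a_{j+1}-(N-j+1)a_{j-1}.
\]
Multiply by $r^j$ and sum over $j<m$. After rearranging,
\begin{multline*}
(1-r^2)\Phi'(r)+(r-\eps)N\Phi(r)\\
=-\Phi_{A^*}(r)-ma_mr^{m-1}+(N-m+1)a_{m-1}r^m .
\end{multline*}
Let $0\le r\le4\eps$, so that $r\le\eta\rho$. Lemma~\ref{lem:positive}, applied to
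$A^*/(2N)$, bounds the first term on the right from above by $2N\tau$. Since
$\|A\|_2\le1$, Lemma~\ref{lem:bounded} gives $|a_j|\le4S\,5^m\rho^{-j}$ for
$j\le m$. Also $m/\rho=\sqrt{m\beta N}\le N$. So each of the other two terms has
absolute value at most $4NS\,5^m\eta^{m-1}$. This is at most $N\tau$, because
$\eta^{m-1}\le\theta^{m/2}$ for $m\ge2$.

By Lemma~\ref{lem:positive}, $\Psi=\Phi+\tau$ is nonnegative on $[0,4\eps]$. The
bounds above give $(1-r^2)\Psi'+(r-\eps)N\Psi\le5N\tau$ on this interval. Hence
\[
\Psi'(r)\le-\eps N\,\Psi(r)+10N\tau\qquad\text{for }r\in[2\eps,4\eps].
\]
Lemma~\ref{lem:bounded} gives $\Psi(2\eps)\le4S\,5^m+\tau$, and~\eqref{eq:range}
gives $\eps^2N\ge Km$. Integrating from $2\eps$, we obtain
\[
\Psi(r)\le(4S\,5^m+\tau)\,e^{-Km}+10N\tau\le11N\tau
\qquad\text{for }r\in[3\eps,4\eps].
\]
Thus $|\Phi|\le11N\tau$ on $[3\eps,4\eps]$. Since $\Phi$ has degree at most $m-1$,
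Fact~\ref{fact:cheb} yields
\[
\Phi(0)\le14^{m-1}\cdot11NS^2\,10^{-3m}\le NS^2\,2^{-6m}.\qedhere
\]
\end{proof}

Both instantiations use the theorem in the following form.

\begin{corollary}[Overlap tradeoff]\label{cor:trade}
There are absolute constants $c_0,\beta_0>0$ such that the following holds. Let
$0<\beta\le\beta_0$ and $\beta^4\le\Delta\le\beta^2$, and suppose that
\[
\Pr_{c,c'}\bigl[\,|\ip c{c'}|>\beta N\,\bigr]\le2^{-\Delta N}
\quad\text{and}\quad
m=\Bigl\lfloor\frac{\Delta N}{\log(1/\beta)}\Bigr\rfloor\ge\max\{2,\log N\}.
\]
Then every proof space of dimension at most $2^m$ refutes at most a $2^{-m}$
fraction of all words at any level $\eps\le c_0\sqrt{\Delta/\beta}\,/\log(1/\beta)$.
\end{corollary}

\begin{proof}
Since $2^{-\Delta N}\le\beta^m$, we have
$\E|\ip c{c'}|^m\le2(\beta N)^m\le(2\beta N)^m$. Also $m/N\le\beta^2$. Apply
Theorem~\ref{thm:main} with $2\beta$ in place of $\beta$, at the level $\eps_*$
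given by $\eps_*^2=m/(2K\beta N\ln(eN/m))$. We have
$m\ge\Delta N/(2\log(1/\beta))$ and $\Delta\ge\beta^4$, so
$\ln(eN/m)\le5\log(1/\beta)$ for small $\beta$. Consequently $\eps_*^2\ge Km/N$ for
small $\beta$, as~\eqref{eq:range} requires, and
\[
\eps_*^2\ge\frac{\Delta}{20K\beta\log^2(1/\beta)} .
\]
Take $c_0=(20K)^{-1/2}$. A word refuted at level $\eps$ is also refuted at level
$\eps_*$, and $NS^22^{-6m}\le2^{-m}$.
\end{proof}

\section{Instantiation I: List Decodable Codes}\label{sec:inst1}

\subsection{The Lower Bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:cubic}]
Let $R$ be the rate. Apply list decodability to the received words $c'$ and $-c'$.
This gives
\[
\Pr_{c,c'}\bigl[\,|\ip c{c'}|>\eps N\,\bigr]\le2\cdot2^{-RN/2}\le2^{-RN/3},
\]
since $RN\ge C\ge6$. Put $\beta=\eps$ and $\Delta=(C/3)\eps^3\log^2(1/\eps)\le R/3$.
Choose $C\ge\max\{3/c_0^2,235\}$, and then choose $\eps_0\le\min\{\beta_0,1/2\}$ so
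that $\eps^4\le\Delta\le\eps^2$ for all $\eps\le\eps_0$. Then
$c_0\sqrt{\Delta/\beta}/\log(1/\beta)\ge\eps$, and the $m$ of
Corollary~\ref{cor:trade} is at least $3\eps^3N\ge\max\{2,\log N\}$. The corollary
thus covers all proof spaces of dimension at most $2^{3\eps^3N}$. By
Claim~\ref{claim:sdp}, it also covers all relaxations of size at most
$2^{\eps^3N}$.
\end{proof}

\subsection{A Matching Construction}

\begin{lemma}[Refutation from local views]\label{lem:local}
Suppose $[N]$ is partitioned into blocks of size $b$, and $\Cc$ has at most $\ell$
distinct restrictions to each block, where $\ell\ge2$. Then a linear programming
relaxation of size at most $\ell N/b$ refutes all but an $e^{-\delta^2N/25}$
fraction of all words at level $\delta=2\sqrt{(\ln\ell)/b}$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the product, over the blocks, of the convex hulls of the
restrictions. It is described by one nonnegative variable for each restriction.
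The function $f(y)=\max_{u\in\mathcal K}\ip yu$ is a sum of $N/b$ maxima. Each
maximum is over at most $\ell$ sums of $b$ random signs, so its mean is at most
$\sqrt{2b\ln\ell}$. Hence $\E f\le\delta N/\sqrt2$. Changing one coordinate of $y$
changes $f$ by at most $2$. The bounded differences inequality gives
$\Pr[f>\delta N]\le\exp(-(1-1/\sqrt2)^2\delta^2N/2)\le e^{-\delta^2N/25}$.
\end{proof}

Explicit concatenated codes of rate $\Omega(\eps^3)$ appear in~\cite{GR08}. For
completeness, here is a short existence proof.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:cubic}]
Let $\ell=2^{\lceil20/\eps\rceil}$ and $b=\lceil16(\ln\ell)/\eps^2\rceil$, so that
$b\le235/\eps^3\le\sqrt\ell$. Draw $\ell$ independent uniform inner words from
$\{\pm1\}^b$. Each has inner product at least $\eps b/2$ with a fixed word with
probability at most $e^{-\eps^2b/8}\le\ell^{-2}$. Since
$2^b\ell^b\ell^{-2b}<1$, we can fix the inner words so that every word of length
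$b$ has such an inner product with fewer than $b$ of them.

Let $N=nb$. Draw $2^{2n}$ words, choosing each of their $n$ blocks independently
and uniformly among the inner words. If $\ip yc\ge\eps N$, then at least $\eps n/2$
blocks contribute at least $\eps b/2$ each. For fixed $y$ and one drawn word, this
has probability at most $2^n(b/\ell)^{\eps n/2}\le2^{-4n}$. The probability that it
happens for some $y$ and $b$ of the drawn words is at most $2^N2^{-2nb}<1$. Fix an
outcome in which it does not.

The resulting code is $(\eps,b)$-list decodable. No word was drawn $b$ times, so
$|\Cc|\ge2^{2n}/b\ge2^n$ for large $n$. The rate is therefore at least $1/b$.
Lemma~\ref{lem:local} applies with $\delta\le\eps$.
\end{proof}

\section{Instantiation II: Balanced Codes and Direct Sums}\label{sec:inst2}

\begin{proof}[Proof of Theorem~\ref{thm:johnson}]
In a $\beta$-balanced code, $|\ip c{c'}|>\beta N$ holds only when $c=c'$. This has
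probability $1/|\Cc|\le2^{-\beta^{2+\gamma}N}$. Apply Corollary~\ref{cor:trade}
with $\Delta=\beta^{2+\gamma}$.
\end{proof}

The exponent $1/2$ is attained by direct sums along walks. Let $G$ be a $d$-regular
graph on $[n]$. The \emph{direct sum} of $z\in\{\pm1\}^n$ has one coordinate for
each walk with $2t$ steps, equal to the product of $z$ over the vertices of the
walk.

\begin{claim}[Refutation for walks]\label{claim:walk}
Fix $d$ and $t$. Every code consisting of such direct sums has a linear programming
relaxation of size $O(N)$ that refutes a $1-o(1)$ fraction of all words at level
$3d^{-t/2}$.
\end{claim}

\begin{proof}
Group the walks by their middle vertex. On each group, a codeword is a
$d^t\times d^t$ sign matrix of rank one, indexed by the two halves of the walk.
Apply Lemma~\ref{lem:local} with $b=d^{2t}$ and $\ell=2^{2d^t}$.
\end{proof}

\begin{remark}
The same grouping applies to Ta-Shma's walks on the wide replacement
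product~\cite{TS17}, where $d^{-2t}=\beta^{2+o(1)}$. For these codes, a linear
program of linear size therefore refutes random words at level $\beta^{1/2+o(1)}$.
By Theorem~\ref{thm:johnson}, no semidefinite program of subexponential size
improves the exponent.
\end{remark}

\begin{thebibliography}{BEH{\etalchar{+}}22}
\providecommand{\etalchar}[1]{$^{#1}$}
\small
\bibitem[AJQST20]{AJQST20} V.~L. Alev, F.~G. Jeronimo, D.~Quintana, S.~Srivastava,
M.~Tulsiani. List decoding of direct sum codes. SODA 2020. arXiv:2011.05467.
\bibitem[BCL94]{BCL94} K.~Ball, E.~Carlen, E.~Lieb. Sharp uniform convexity and
smoothness inequalities for trace norms. \emph{Invent. Math.} 115, 1994.
\bibitem[BEH+22]{BEHSWZ22} A.~Bandeira, A.~El Alaoui, S.~Hopkins, T.~Schramm,
A.~Wein, I.~Zadik. The Franz--Parisi criterion and computational trade-offs in high
dimensional statistics. NeurIPS 2022.
\bibitem[BHK+16]{BHKKMP16} B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra,
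A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique
problem. FOCS 2016.
\bibitem[Bha97]{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem[BRW08]{BRW08} A.~Ben-Aroya, O.~Regev, R.~de Wolf. A hypercontractive
inequality for matrix-valued functions with applications to quantum computing and
LDCs. FOCS 2008.
\bibitem[Dor24]{Dor24} D.~Doron. Binary codes with distance close to half. ECCC
TR24-159.
\bibitem[FMP+15]{FMPTW15} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, R.~de
Wolf. Exponential lower bounds for polytopes in combinatorial optimization.
\emph{J. ACM} 62, 2015.
\bibitem[For02]{For02} J.~Forster. A linear lower bound on the unbounded error
probabilistic communication complexity. \emph{J. Comput. Syst. Sci.} 65, 2002.
\bibitem[GL15]{GL15} B.~Ghazi, E.~Lee. LP/SDP hierarchy lower bounds for decoding
random LDPC codes. SODA 2015.
\bibitem[GPT13]{GPT13} J.~Gouveia, P.~Parrilo, R.~Thomas. Lifts of convex sets and
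cone factorizations. \emph{Math. Oper. Res.} 38, 2013.
\bibitem[GR08]{GR08} V.~Guruswami, A.~Rudra. Explicit codes achieving list decoding
capacity: error-correction with optimal redundancy. \emph{IEEE Trans. Inf. Theory}
54, 2008.
\bibitem[HKLM20]{HKLM20} M.~Hopkins, D.~Kane, S.~Lovett, G.~Mahajan. Point location
and active learning: learning hyperplanes almost optimally. FOCS 2020.
\bibitem[JMST25]{JMST25} F.~G. Jeronimo, T.~Mittal, S.~Srivastava, M.~Tulsiani.
Explicit codes approaching generalized Singleton bound using expanders.
arXiv:2502.07308.
\bibitem[JQST20]{JQST20} F.~G. Jeronimo, D.~Quintana, S.~Srivastava, M.~Tulsiani.
Unique decoding of explicit $\eps$-balanced codes near the Gilbert--Varshamov
bound. FOCS 2020.
\bibitem[KL26]{KL26} P.~K. Kothari, A.~D. Lin. Exponential lower bounds on
semidefinite programming relaxations for CSPs. arXiv:2612.02300.
\bibitem[LRS15]{LRS15} J.~R. Lee, P.~Raghavendra, D.~Steurer. Lower bounds on the
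size of semidefinite programming relaxations. STOC 2015.
\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}.
Cambridge, 2014.
\bibitem[Ope26]{OAI26} OpenAI. Exponential PSD rank of positively shifted matching
matrices. Preprint, github.com/openai/math, 2026.
\bibitem[RR23]{RR23} S.~Richelson, S.~Roy. Gilbert and Varshamov meet Johnson:
list-decoding explicit nearly-optimal binary codes. FOCS 2023.
\bibitem[RX16]{RX16} \'E.~Ricard, Q.~Xu. A noncommutative martingale convexity
inequality. \emph{Ann. Probab.} 44, 2016.
\bibitem[TS17]{TS17} A.~Ta-Shma. Explicit, almost optimal, epsilon-balanced codes.
STOC 2017.
\end{thebibliography}

\appendix
\section{Auxiliary Facts}\label{app}

\begin{fact}[Hessian of a trace power]\label{fact:hess}
Let $q\in(0,1]$ and $p=1+q$. Let $M\succ0$ have eigenvalues $\lambda_i$, and write
the symmetric matrix $E$ in an eigenbasis of $M$. Then
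\[
\Q_M(E)=p\sum_{i,j}E_{ij}^2\,\frac{\lambda_i^q-\lambda_j^q}{\lambda_i-\lambda_j},
\]
where the quotient is $q\lambda_i^{q-1}$ when $\lambda_i=\lambda_j$. Moreover:
\begin{enumerate}
\item $\Q_{aM}(E)=a^{q-1}\Q_M(E)$ for $a>0$;
\item $\Q_M(E)\ge q\sum_{i,j}E_{ij}^2\max(\lambda_i,\lambda_j)^{q-1}$;
\item $\Q_M(E)\ge\Q_{M'}(E)$ whenever $M\preceq M'$.
\end{enumerate}
\end{fact}

\begin{proof}
The displayed identity is the Daleckii--Krein formula~\cite[Chapter~V]{Bha97}.
Item~1 is immediate, and item~2 is the mean value theorem. Item~3 is trivial for
$q=1$. For $q<1$, the representation
$x^q=\frac{\sin\pi q}\pi\int_0^\infty\frac{x}{x+z}z^{q-1}dz$ gives
\[
\Q_M(E)=\frac{p\sin\pi q}\pi\int_0^\infty
z^q\Tr\bigl(E(M+z\,\mathrm{Id})^{-1}E(M+z\,\mathrm{Id})^{-1}\bigr)\,dz .
\]
Inversion reverses the PSD order, and $\Tr(EYEY')$ is nondecreasing in each of the
PSD matrices $Y$ and $Y'$.
\end{proof}

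\begin{fact}[Hypercontractivity]\label{fact:hyper}
A matrix-valued function $F$ of degree at most $n$ on $\cube$ satisfies
$\|F\|_4\le3^{n/2}\|F\|_2$.
\end{fact}

\begin{proof}
The scalar case is Bonami's lemma~\cite[Chapter~9]{OD14}. Applying it to each entry
gives
$\|F\|_4^2=\|\sum_{i,j}F_{ij}^2\|_2\le\sum_{i,j}\|F_{ij}\|_4^2\le3^n\|F\|_2^2$.
\end{proof}

\begin{fact}[Chebyshev extrapolation]\label{fact:cheb}
If a real polynomial $\Phi$ of degree at most $n$ satisfies $|\Phi|\le a$ on
$[3\eps,4\eps]$, then $|\Phi(0)|\le14^na$.
\end{fact}

\begin{proof}
The increasing affine map from $[3\eps,4\eps]$ onto $[-1,1]$ sends $0$ to $-7$. By
the extremal property of the Chebyshev polynomials $T_n$, we have
$|\Phi(0)|\le T_n(7)\,a\le14^na$.
\end{proof}

\end{document}
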